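\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}.}

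\begin{document}

\title[Complete intersection structures on curves]
{Complete intersection structures on curves in regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every one-dimensional ideal of an excellent regular local ring with residue field of positive characteristic is a set-theoretic complete intersection. The ring need not be complete or henselian, it may be ramified, and the residue field may be finite or imperfect. The local equations have a uniform shape at the generic points of the curve, which makes it possible to patch them. It follows that a curve in an excellent regular affine scheme supports a local complete intersection whenever its singular points have positive residue characteristic.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction} \label{section-intro}

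Let $R$ be a regular ring. In this paper a \emph{curve} in $\Spec R$ is a non-empty reduced closed subscheme $X = \Spec R/I$ whose irreducible components have dimension one and whose normalization is finite over $X$. The last condition holds automatically if $R$ is excellent or, more generally, a Nagata ring. Suppose that all components of $X$ have codimension $m$. Then $X$ is a \emph{set-theoretic complete intersection} if $I$ is the radical of an ideal with $m$ generators. We study two questions about the multiple structures carried by $X$.
\medskip

\noindent {\bf Problems.} Let $X \subset \Spec R$ be a curve.

(1) If $R$ is local, is $X$ a set-theoretic complete intersection?

(2) In general, is $X$ the support of a local complete intersection?
\medskip

Problem (1) is an old question; see the surveys \cite{L} and \cite{DC}. Cowsik \cite{C} showed that the answer is positive for a prime ideal with Noetherian symbolic Rees algebra, but this hypothesis can fail \cite{R}. Problem (2) links the local question to the global one. Indeed, by work of Ferrand, Szpiro, Boraty\'nski and Mohan Kumar (cf.\ \cite{S}, \cite{MK}), a local complete intersection curve in affine space is a set-theoretic complete intersection.

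The closest earlier results concern polynomial rings and complete rings. Cowsik and Nori \cite{CN} solved both problems for curves in affine space over a field of characteristic $p>0$. They project the curve birationally into a plane and descend the remaining equations by Frobenius. For formal curves we refer to \cite{F}, where $p$-th powers and Weierstrass preparation are used over a complete discrete valuation ring of mixed characteristic.

These arguments need projections, which a general regular local ring does not have. Moreover, one cannot simply pass to the completion. Equations of $X$ in $\widehat R$ can be approximated by elements of $I$, but in general the multiple structure then breaks up and new components appear.

Our purpose is to remove these restrictions on the ring. We answer Problem (1) positively for every regular local ring with residue field of positive characteristic (Theorem \ref{thm-local}). We answer Problem (2) positively whenever the singular points of $X$ have positive residue characteristic (Theorem \ref{thm-global}). Residue characteristic zero is not treated here.
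\smallskip

The paper is arranged as follows. Section 2 provides a substitute for the projection. By blowing up regular centers of codimension two we find a hypersurface through $X$ on whose normalization the curve becomes regular. In Section 3 we apply the Frobenius argument of \cite{CN} to this hypersurface. This requires a regular parameter dividing $p$, which exists after blowing up the closed point.

In Section 4 we descend from that blow-up to $R$. The point is to put the curve on a complete intersection surface whose exceptional curve carries only torsion line bundles in degree zero. Finally, in Section 5 the local structures are patched by approximation. As an application we obtain the theorem of Cowsik and Nori over regular coefficient rings of any dimension.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Hypersurfaces containing a curve} \label{section-hyper}

There is no assumption on the characteristic in this section.

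\begin{definition} \label{def-adapted}
A \emph{marked ring} consists of a regular local ring $(R,\fm,k)$ of dimension $m+1 \geq 2$, a regular system of parameters $u,v,x_2,\ldots,x_m$, an element
$$
t = (\mbox{unit}) \cdot u^a v^b \quad \mbox{with} \; a, b \geq 0, \; a+b>0,
$$
and a curve $X = \Spec R/I$ having no component in $V(t)$. We put $\fz := (u,v)$.

An element $F \in I$ is \emph{adapted} if the following conditions hold.
\begin{itemize}
\item[(a)] $\sqrt{(F,t)} = \fz$.
\item[(b)] The ring $A := R/(F)$ is reduced, its normalization $B$ is finite over $A$, and $A_t = B_t$.
\item[(c)] Put $I_B := IB_t \cap B$. For every maximal ideal $\fn$ of $B$ the ring $B_\fn$ is regular and has a regular system of parameters $\tau,x_2,\ldots,x_m$ such that $\sqrt{tB_\fn} = \tau B_\fn$ and $(B/I_B)_\fn$ is a discrete valuation ring with uniformizer $\tau$.
\end{itemize}
\end{definition}

\begin{proposition} \label{prop-adapted}
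For every marked ring there are $F \in I$ and $M \geq 1$ such that each $G \in I$ with $G \equiv F \pmod{\fz^M}$ is adapted.
\end{proposition}

The proof is an induction along blow-ups, in the spirit of MacLane's construction of key polynomials \cite{M}. We first describe a single step.

\begin{construction} \label{constr}
Let $W \subset \operatorname{Proj} R[U,V]$ be the blow-up of $\Spec R$ along $\fz$, where $U,V$ correspond to $u,v$. Its exceptional divisor is $E = \PP^1_{R/\fz}$. The strict transform $X'$ of $X$ is the blow-up of $X$ along $\fz$. It is finite and birational over $X$. Let $\xi_1,\ldots,\xi_s \in \PP^1_k$ be its closed points.

For each $j$ choose a form $P_j \in R[U,V]$ lifting an irreducible form that defines $\xi_j$. The choice is free except for two rules: if $\xi_j$ is the point $U=0$ and $a>0$, we take $P_j = U$; if $\xi_j$ is the point $V=0$ and $b>0$, we take $P_j = V$. The scheme $Z_j := E \cap V(P_j)$ is finite over $R$, and $\xi_j$ is its only closed point.

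Put $R_j := \cO_{W,\xi_j}$ and
$$
(u_j,v_j) := \left\{ \begin{array}{ll}
(v, \, P_j(u/v,1)) & \mbox{if $\xi_j$ is the point $U = 0$,} \\[2pt]
(u, \, P_j(1,v/u)) & \mbox{otherwise.}
\end{array} \right.
$$
Then $u_j,v_j,x_2,\ldots,x_m$ is a regular system of parameters of $R_j$. The two rules ensure that $t$ is a unit times a monomial in $u_j,v_j$, and this monomial is divisible by $u_j$. Thus $R_j$ is a marked ring, with the same $t, x_2,\ldots,x_m$ and with the ideal $I_j$ of $X'$. We write $\fz_j := (u_j,v_j)$.
\end{construction}

\begin{lemma} \label{lem-step}
If Proposition \ref{prop-adapted} holds for $R_1,\ldots,R_s$, then it holds for $R$.
\end{lemma}

\begin{proof}
Let $F_j \in I_j$ be given by the proposition, with a common exponent $M$. Since $u_j$ divides $t$, condition (a) gives $\sqrt{(F_j,u_j)} = \fz_j$. The ring $R_j/(u_j)$ is factorial, so
$$
F_j \equiv (\mbox{unit}) \cdot v_j^{n_j} \pmod{u_j} \quad \mbox{for some} \; n_j \geq 1.
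$$
Put $P := \prod_j P_j^{n_j}$ and $D := \deg P$.

The scheme $\Spec R_j/(F_j,u_j^M)$ is a nilpotent thickening of the local scheme $Z_j$, hence a closed subscheme of $W$. Let $Y$ be the union of these schemes and $X'$. It is finite over $R$. Its ideal at $\xi_j$ contains $F_j$. Therefore $Y \cap E$ is a subscheme of the affine scheme $E \cap V(P)$. As $H^1(E,\cO_E) = 0$, the restriction map
$$
H^0(E,\cO(D)) \to H^0(Y \cap E, \cO(D))
$$
is surjective. Its target is $Q/\fz Q$, where $Q := H^0(Y,\cO(D))$. By Nakayama's lemma $R[U,V]_D \to Q$ is surjective. The image of $P$ lies in $\fz Q$. Hence there is a form $H \in R[U,V]_D$ which vanishes on $Y$ and satisfies $H \equiv P \pmod{\fz}$. Put $F := H(u,v) \in I$.

Let $G \in I$ be congruent to $F$ modulo $\fz^{D+M}$. We show that $G$ is adapted. Write $G = H'(u,v)$ with a form $H'$ of degree $D$ such that $H' \equiv H \pmod{\fz^M}$. The local equation of $T := V(H') \subset W$ at $\xi_j$ is $h_j := G/u_j^D$. It lies in $I_j$, because $u_j$ is a non-zerodivisor on $X'$. Furthermore,
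$$
h_j = c_j F_j + d_j u_j^M \quad \mbox{with} \; c_j, d_j \in R_j.
$$
Modulo $u_j$ both $h_j$ and $F_j$ are unit multiples of $v_j^{n_j}$. Thus $c_j$ is a unit, and $h_j/c_j$ is adapted by the choice of $M$.

Since $T \cap E = E \cap V(P)$, the scheme $T$ is finite over $R$. So $T = \Spec A'$, where $A'$ is semilocal with local rings $R_j/(h_j)$. The set $T \cap V(t)$ is the union of the $Z_j$, and $T \to V(G)$ is an isomorphism outside $V(\fz)$. This proves (a) for $G$. In particular, $t$ is a non-zerodivisor on $A = R/(G)$, and we get
$$
A \subset A' \subset A_t.
$$
Hence $A$ is reduced and has the same normalization as $A'$. Now (b) and (c) follow from the corresponding properties of the $h_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-adapted}]
Put $O := R/I$, and let $\overline O$ be its normalization. We use induction on the triple of lengths
$$
(\delta,e,\lambda) := \bigl( \ell(\overline O/O), \; \ell(O/\fz O), \; \ell(O/uvO) \bigr),
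$$
ordered lexicographically. Here $\delta$ and $e$ are finite, while $\lambda$ may be infinite. By Lemma \ref{lem-step} we are done if Construction \ref{constr} can be carried out so that the triple drops for every $R_j$.

If $\fz O$ is not principal, then $X' \to X$ is not an isomorphism, and $\delta$ drops. Thus, interchanging $u$ and $v$ if necessary, we may assume $\fz O = uO$. Choose $c \in R$ with $v - cu \in I$. Then $X' \cong X$ and $s = 1$, and $v/u = c$ on $X'$. Hence $\delta$ is unchanged, and $e$ does not increase because $u_1 = u$. There are three cases.
\medskip

\noindent\underline{Case 1}. \emph{$b > 0$ and $c \in \fm$.} Then $P_1 = V$ and $u_1v_1 = v$. Both $u$ and $v$ are non-zerodivisors on $O$. So $\lambda$ is finite, and it drops.
\medskip

\noindent\underline{Case 2}. \emph{$b = 0$ or $c \notin \fm$, and $uO \neq \fm O$.} Then $x_i \notin uO$ for some $i$. The rules of Construction \ref{constr} allow the choice $P_1 = V - (c+x_i)U$. It gives $v_1 = -x_i$ on $X'$. Therefore $e$ drops.
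\medskip

\noindent\underline{Case 3}. \emph{$b = 0$ or $c \notin \fm$, and $uO = \fm O$.} Here we conclude directly, with $F := v - cu$ and $M := 2$. If $G \in I$ is congruent to $F$ modulo $\fz^2$, then $(u,G) = \fz$. Thus $A = R/(G)$ is regular with parameters $u,x_2,\ldots,x_m$. In $A$ we have $v = c'u$ with $c' \equiv c \pmod u$, so $t$ is a unit multiple of $u^{a+b}$. Since $O$ is a discrete valuation ring with uniformizer $u$, the element $G$ is adapted, with $B = A$ and $\tau = u$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Construction of equations} \label{section-equations}

From now on $p$ is a prime number. The strict transform of an irreducible curve may have several closed points, so we have to work with semilocal rings.

\begin{proposition} \label{prop-semilocal}
Let $S$ be a regular semilocal ring whose maximal ideals have height $m+1 \geq 2$. Let $t,x_2,\ldots,x_m \in S$ be part of a regular system of parameters at every maximal ideal, and assume $p \in tS$. Let $X = \Spec S/I$ be a curve which contains all closed points and has no component in $V(t)$.

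Then there are $F \in I$, elements $g_2,\ldots,g_m \in S_t$ with $I_t = (F,g_2,\ldots,g_m)$, and an integer $q_0 \geq 1$ with the following property. For every positive multiple $q$ of $q_0$ there are $F_2,\ldots,F_m \in S$ such that $\sqrt{(F,F_2,\ldots,F_m)} = I$ and
$$
F_i \equiv x_i^q \pmod{tS}, \qquad F_i \equiv g_i^q \pmod{FS_t}.
$$
\end{proposition}

The following well-known fact takes the place of the Frobenius map.

\begin{lemma} \label{lem-power}
Let $\fa$ be an ideal containing $p$. If $f \equiv g \pmod{\fa}$ and $p^r$ divides $q$, then $f^q \equiv g^q \pmod{\fa^{r+1}}$.
\end{lemma}

\begin{proof}
For $n \geq 1$, a congruence modulo $\fa^n$ yields a congruence of $p$-th powers modulo $p\fa^n + \fa^{pn} \subset \fa^{n+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-semilocal}]
Let $\fn_1,\ldots,\fn_s$ be the maximal ideals. Choose $v_j \in S$ such that $t,v_j,x_2,\ldots,x_m$ generate $\fn_jS_{\fn_j}$ and $v_j \notin \fn_l$ for $l \neq j$. The ideals $\fz_j := (t,v_j)$ are pairwise comaximal, and the rings $S/\fz_j$ are local. We view $S_{\fn_j}$ as a marked ring with $u = t$ and $v = v_j$. By the Chinese remainder theorem the map
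$$
I \to \prod_j I_{\fn_j}/\fz_j^M I_{\fn_j}
$$
is surjective for every $M$. Hence Proposition \ref{prop-adapted} yields an element $F \in I$ which is adapted at all $\fn_j$ simultaneously.

Let $B$ be the normalization of $A := S/(F)$, and put $I_B := IB_t \cap B$. The ring $B$ is finite over $A$, and $B_t = A_t$. Since $B$ is semilocal, the locally principal ideal $\sqrt{tB}$ has a generator $\tau$. By condition (c) the class of $x_i$ in $B/I_B$ is divisible by $\tau$. Thus we find
$$
g_i = x_i - c_i \tau \in I_B \quad (2 \leq i \leq m)
$$
with $c_i \in B$. At every maximal ideal both $B/(g_2,\ldots,g_m)$ and its quotient $B/I_B$ are discrete valuation rings. It follows that $I_B = (g_2,\ldots,g_m)$. We use the same names for lifts of the $g_i \in A_t$ to $S_t$.

A power of $t$ annihilates $B/A$. Hence $\tau^{r+1} B \subset tA$ for some $r$. Put $q_0 := p^r$. As $p \in \tau B$, Lemma \ref{lem-power} gives
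$$
g_i^q \in x_i^q + tA
$$
for every multiple $q$ of $q_0$. Let $F_i \in x_i^q + tS$ be a lift of $g_i^q$. Then $V(F,F_2,\ldots,F_m)$ is the image of $V(I_B)$ under the finite surjection $\Spec B \to \Spec A$. This image is $X$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Curves in regular local rings} \label{section-local}

For use in the next section we keep track of the generic shape of the multiple structures.

\begin{definition} \label{def-type}
Let $I$ be the ideal of a curve of codimension $m$ in $\Spec R$. An ideal $J$ with radical $I$ has \emph{type} $(q,N)$ if for every minimal prime $\fp$ of $I$ there are a regular system of parameters $f,g_2,\ldots,g_m$ of $R_\fp$ and elements $c_i \in R_\fp$ such that
$$
J_\fp = (f^N, \; g_2^q + c_2 f, \ldots, \; g_m^q + c_m f).
$$
In this case $R_\fp/J_\fp$ has length $Nq^{m-1}$.
\end{definition}

\begin{theorem} \label{thm-local}
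Let $(R,\fm,k)$ be a regular local ring of dimension $m+1$ such that $k$ has characteristic $p>0$. Then every curve $X = \Spec R/I$ is a set-theoretic complete intersection.

More precisely, let $m \geq 2$. If $q$ is sufficiently divisible, and $N$ is sufficiently divisible in terms of $q$, then $I$ is the radical of an ideal of type $(q,N)$ with $m$ generators.
\end{theorem}

We need two lemmas. The first one supplies the exceptional curve of the surface on which $X$ will be a principal divisor up to multiplicity. It is essential that its equations can be taken of arbitrarily large degree.

\begin{lemma} \label{lem-curve}
Let $k$ be a field of characteristic $p$, and let $\Sigma \subset \PP^m_k$, $m \geq 2$, be a finite non-empty set of closed points. Let $O$ be the semilocal ring of $\PP^m_k$ at $\Sigma$, with Jacobson radical $\fr$. Then there are $x_2,\ldots,x_m \in O$, forming part of a regular system of parameters at each point of $\Sigma$, with the following property. For all $n \geq 2$ and $D_0$ there are forms $\beta_2,\ldots,\beta_m$ of degree $\geq D_0$ such that
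\begin{itemize}
\item[(a)] the hypersurface $V(\beta_i)$ has an equation in $O$ which is congruent to $x_i$ modulo $\fr^n$;
\item[(b)] $\Gamma := V(\beta_2,\ldots,\beta_m)_{\rm red}$ is irreducible of dimension one, and every line bundle of degree zero on $\Gamma$ has finite order.
\end{itemize}
\end{lemma}

\begin{proof}
First let $k$ be finite. We use the following consequence of \cite{P}, Theorem 1.2. Let $Z \subset \PP^m_k$ be a finite subscheme, and let $U$ be a smooth quasi-projective subscheme of pure dimension $d \geq 1$ disjoint from $Z$. Then there are forms of arbitrarily large degree which have a prescribed restriction to $Z$ (after dehomogenizing by a coordinate on each component) and cut $U$ in a smooth scheme of dimension $d-1$. Take any $x_2,\ldots,x_m$ that are part of a regular system of parameters at each point of $\Sigma$, and apply this result $m-1$ times with $Z = \Spec O/\fr^n$. We obtain forms satisfying (a) whose intersection is a regular curve. As a complete intersection it is connected, hence irreducible. Its group of line bundles of degree zero is finite.

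Now let $k$ be infinite.

\step{1} Choose an affine chart containing $\Sigma$, with coordinates $y_1,\ldots,y_m$ such that $y_1$ is injective on $\Sigma(\overline k)$. Then for $\xi \in \Sigma$ the field $k(\xi)$ is purely inseparable over $k(y_1(\xi))$. Fix a power $Q$ of $p$ exceeding the degrees of these extensions. We construct
$$
x_i = y_i^Q - \varphi_i(y_1,\ldots,y_{i-1})
$$
inductively, such that $C_i := V(x_2,\ldots,x_i) \subset \Aff^i$ contains the projection of $\Sigma$ and is regular there. We start with $C_1 = \Aff^1$.

Suppose $C_{i-1}$ is given, and let $\xi \in \Sigma$. The local ring of $C_{i-1}$ at the image of $\xi$ is a discrete valuation ring. Let $\pi$ be a uniformizer. The minimal polynomial of $y_i(\xi)$ over the residue field is the reduction of $y_i^{Q'} - b$, where $b$ belongs to this local ring and $Q' < Q$ is a power of $p$. The points of $\Sigma$ have distinct images in $C_{i-1}$. So we can choose $\varphi_i$ with
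$$
\varphi_i \equiv b^{Q/Q'} + \pi \pmod{\pi^2}
$$
for all $\xi$ at once. The maximal ideal of $C_{i-1} \times \Aff^1$ at the image of $\xi$ is $(\pi, y_i^{Q'} - b)$. Modulo its square we have
$$
x_i \equiv (y_i^{Q'} - b)^{Q/Q'} - \pi \equiv -\pi.
$$
Thus $C_i$ is as required. The regularity of $C_m$ shows that $x_2,\ldots,x_m$ are part of a regular system of parameters at each point of $\Sigma$.

\step{2} Choose a monic polynomial $\psi_i \in k[y_{i-1}]$ which lies in $\fr^n$ and whose degree exceeds $D_0$ and $\deg x_i$. A high power of a monic polynomial vanishing on $\Sigma$ will do. Let $\beta_i$ be the homogenization of $x_i + \psi_i$. Then (a) holds.

At infinity the forms $\beta_i$ cut out the single rational point $y_1 = \ldots = y_{m-1} = 0$. In the affine chart the $i$-th equation expresses $y_i^Q$ as a polynomial in $y_1,\ldots,y_{i-1}$. Hence the affine part of $\Gamma$ maps to the $y_1$-line by a finite universal homeomorphism. Since $\Gamma$ has no isolated point, it is an irreducible curve.

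Put $y_1 = w^{Q^{m-1}}$ with a variable $w$ and solve the equations successively. Then $y_i$ becomes a polynomial in $w^{Q^{m-i}}$ over a finite purely inseparable extension $k'$ of $k$. The resulting map $\PP^1_{k'} \to \Gamma$ is finite and bijective, with purely inseparable residue field extensions. For a finite universal homeomorphism of schemes of finite type over $k$, the kernel of the pull-back map on Picard groups is a $p$-power torsion group (\cite{K}, Lemma 1.4). This gives (b).
\end{proof}

The second lemma is a variant of an argument of Artin \cite{A} and Keel \cite{K}. For such arguments in mixed characteristic see \cite{W}.

\begin{lemma} \label{lem-pic}
Let $(R,\fm)$ be a Noetherian local ring with $p \in \fm$. Let $T$ be a projective $R$-scheme whose reduced closed fiber $\Gamma$ has dimension one. Assume that $\fm\cO_T$ is a quotient of an ample line bundle $\cL$. Then the kernel of $\Pic T \to \Pic \Gamma$ is a torsion group.
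\end{lemma}

\begin{proof}
Let $T_n \subset T$ be defined by $\fm^n$. The sheaf $\mathcal F_n := \fm^n\cO_T/\fm^{n+1}\cO_T$ is a quotient of $\cL^n|_{T_1}$. As $\dim T_1 = 1$, there is an $n_0 \geq 1$ with $H^1(\mathcal F_n) = 0$ for all $n \geq n_0$.

Let $\cM$ be trivial on $\Gamma$. On $T_{n_0}$ it has transition functions which are congruent to $1$ modulo the nilradical. The nilradical contains $p$. By Lemma \ref{lem-power} some power $\cM^e$ is trivial on $T_{n_0}$. The obstruction to lifting a section of $\cM^e$ from $T_n$ to $T_{n+1}$ lies in $H^1(\cM^e \otimes \mathcal F_n) \cong H^1(\mathcal F_n)$. Hence a generator on $T_{n_0}$ lifts compatibly to all $T_n$. By the theorem on formal functions there is a section of $\cM^e$ on $T$ which generates along $T_1$. Its zero locus is closed and misses the closed fiber, so it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
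If $m \leq 1$, then $I$ is principal. Assume $m \geq 2$.

\step{1} Let $W$ be the blow-up of $\Spec R$ along $\fm$, with exceptional divisor $E = \PP^m_k$. The line bundle $\cL := \cO_W(-E)$ is ample, and $H^0(W,\cL^D) = \fm^D$ for $D \geq 0$. The strict transform $X'$ of $X$ is finite over $R$. Let $\Sigma \subset E$ be its set of closed points.

Let $S$ be the semilocal ring of $W$ at $\Sigma$, let $\fn$ be its Jacobson radical, and let $t \in S$ be an equation of $E$. Then $X' = \Spec S/I'$ for an ideal $I'$. Every ideal of $S$ with radical $I'$ defines a thickening of $X'$, which is a closed subscheme of $W$. Note that $p \in \fm S = tS$, and that $S/tS$ is the ring $O$ of Lemma \ref{lem-curve}.

Lift the elements $x_2,\ldots,x_m$ of that lemma to $S$ and apply Proposition \ref{prop-semilocal} to $X'$. For every sufficiently divisible $q$ we get an ideal
$$
J' = (F,F_2,\ldots,F_m) \subset S \quad \mbox{with} \; \sqrt{J'} = I' \; \mbox{and} \; F_i \equiv x_i^q \pmod t.
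$$
Let $Y$ and $Y^+$ be the closed subschemes of $W$ defined by $J'$ and $\fn J'$, respectively.

\step{2} We construct a surface on which $Y$ is a Cartier divisor. Choose $n \geq 2$ with $\fr^n \subset \fn J' O$. By Serre's vanishing theorem there is a $D_0$ such that
$$
\fm^D \to H^0(E \cup Y^+, \cL^D)
$$
is surjective for all $D \geq D_0$. Let $\beta_2,\ldots,\beta_m$ and $\Gamma$ be given by Lemma \ref{lem-curve}, and put $D_i := q \deg \beta_i$. In a suitable trivialization of $\cL^{D_i}$ over $\Spec S$, the section $\beta_i^q$ on $E$ and the section $F_i$ on $Y^+$ agree on $E \cap Y^+$. They glue to a section on $E \cup Y^+$, which we lift to $G_i \in \fm^{D_i}$.

Let $T \subset W$ be the common zero scheme of $G_2,\ldots,G_m$, viewed as sections of the bundles $\cL^{D_i}$. Its reduced closed fiber is $\Gamma$. Its equations in $S$ have the form
$$
F_i + \sum_{l=2}^m a_{il} F_l + a_i F \quad \mbox{with} \; a_{il}, a_i \in \fn.
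$$
The matrix $1 + (a_{il})$ is invertible. Thus the ideal of $T$ in $S$ is
$$
(F_2 + c_2F, \ldots, F_m + c_mF) \leqno(*)
$$
for some $c_i \in S$. Together with $F$ these elements form a regular sequence generating $J'$. Hence $Y$ is an effective Cartier divisor on $T$ with local equation $F$.

\step{3} Let $a$ and $b$ be the degrees of $\cO_T(Y)$ and $\cL$ on $\Gamma$. Both are positive, since $Y$ meets $\Gamma$ exactly in $\Sigma$. The line bundle
$$
\cM := \cO_T(-bY) \otimes \cL^a
$$
has degree zero on $\Gamma$. By Lemmas \ref{lem-curve} and \ref{lem-pic} some power $\cM^e$ is trivial. Let $h$ be the image of a generator under the natural map $\cM^e \to \cO_T$. Then $h$ vanishes on $\Gamma$, and on $T \setminus E$ it generates the ideal of $ebY$.

The ring $B := H^0(T,\cO_T)$ is finite over $A := R/(G_2,\ldots,G_m)$, and $A \to B$ is an isomorphism away from $\fm$. Hence $\fm^r B$ is contained in the image of $A$ for some $r$. The proper dominant map $T \to \Spec B$ is surjective. Therefore $h$ lies in every maximal ideal of $B$, and a power $h^{e'}$ lies in $\fm^r B$. Choose a preimage $G_1 \in R$ of $h^{e'}$ and put $N := ee'b$.

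On $\Spec R \setminus \{\fm\} = W \setminus E$ the ideal $J := (G_1,\ldots,G_m)$ defines the divisor $NY$ of $T$. Thus $\sqrt J = I$. By $(*)$ and the congruences $F_i \equiv g_i^q \pmod{FS_t}$ of Proposition \ref{prop-semilocal}, the ideal $J$ has type $(q,N)$. Replacing $G_1$ by its powers we obtain all multiples of $N$.
\end{proof}

\begin{remark}
The finiteness of the normalization of $X$ is needed for the induction in Proposition \ref{prop-adapted}. The hypothesis on the residue characteristic enters through Lemmas \ref{lem-power} and \ref{lem-curve}. In characteristic zero the corresponding kernels of maps of Picard groups contain vector spaces over $\mathbb Q$, so the argument does not carry over.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Curves in regular affine schemes} \label{section-global}

A multiple structure without embedded points is determined by its stalks at the generic points of the curve. Hence structures chosen independently at two singular points usually do not fit together. The second part of Theorem \ref{thm-local} allows us to overcome this.

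\begin{theorem} \label{thm-global}
Let $R$ be a regular ring, and let $X = \Spec R/I$ be a curve all of whose components have codimension $m$. Assume that the residue field of every non-regular point of $X$ has positive characteristic. Then $I$ is the radical of an ideal which is locally generated by $m$ elements.
\end{theorem}

The claim is clear if $m \leq 1$, so let $m \geq 2$. The set $\Sigma$ of non-regular points of $X$ is finite. Their residue characteristics may differ. Nevertheless, by Theorem \ref{thm-local} we can fix $q$, and then $N$, such that $I_s$ is the radical of an ideal of type $(q,N)$ with $m$ generators for every $s \in \Sigma$. At a regular closed point this holds trivially.

Put $n := Nq^{m-1} + 1$ and $\Lambda := R/I^{(n)}$. The total ring of fractions of $\Lambda$ is the Artinian ring
$$
K = \prod_{\fp} R_\fp/\fp^n R_\fp,
$$
where $\fp$ runs through the minimal primes of $I$. For a closed point $s \in X$ we have $\Lambda_s \subset K_s$. We make $K_s$ a topological ring by taking the sets $\theta\Lambda_s$, with $\theta$ a non-zerodivisor of $\Lambda_s$, as basic neighborhoods of zero.

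A \emph{datum} over $K_s$ is a pair $(z,c)$, where $z = (f,g_2,\ldots,g_m)$ generates $IK_s$ and $c = (c_2,\ldots,c_m) \in K_s^{m-1}$. Let $J(z,c) \subset R_s$ be the preimage of
$$
(f^N, \; g_2^q + c_2f, \ldots, \; g_m^q + c_mf) K_s. \leqno(+)
$$
This is an unmixed ideal of type $(q,N)$. By the choice of $n$, every unmixed ideal of type $(q,N)$ with radical $I_s$ arises in this way. We call the datum \emph{good} if $J(z,c)$ is generated by $m$ elements.

\begin{lemma} \label{lem-open}
A datum over $K_s$ which is sufficiently close to a good datum is good.
\end{lemma}

\begin{proof}
Let $J = (a_1,\ldots,a_m)$ belong to the good datum and $J'$ to a nearby one. Choose a non-unit $\theta \in R_s$ outside the minimal primes of $I_s$. Express the $a_i$ as $K_s$-linear combinations of the generators in $(+)$. If the second datum is close enough, the same combinations of its generators lie in $a_i + \theta\Lambda_s$. Hence
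$$
J + (\theta) \subset J' + (\theta).
$$
The rings $R_s/J$ and $R_s/J'$ are Cohen-Macaulay of dimension one and have the same length at each minimal prime. So they have the same length modulo $\theta$, and the inclusion is an equality. It follows that $J'/\theta J' \cong (J' + (\theta))/(\theta)$ has $m$ generators. Now apply Nakayama's lemma.
\end{proof}

Next we record the usual strong approximation argument.

\begin{lemma} \label{lem-approx}
Let $\Delta$ be a finite set of closed points of $X$. Given $a_s \in K_s$ for $s \in \Delta$, there is an $a \in K$ which is arbitrarily close to $a_s$ for $s \in \Delta$ and lies in $\Lambda_s$ for all other closed points. The same holds for $\SL_m(K)$, $\SL_m(K_s)$ and $\SL_m(\Lambda_s)$.
\end{lemma}

\begin{proof}
Let $\theta \in \Lambda$ be a non-zerodivisor vanishing to high order along $\Delta$. Every element of $K/\theta\Lambda$ is supported at finitely many closed points. Therefore
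$$
K/\theta\Lambda = \bigoplus_s K_s/\theta\Lambda_s,
$$
which proves the first claim. Since $K_s$ is Artinian, $\SL_m(K_s)$ is generated by elementary matrices. Inserting identity factors, we can write the finitely many given matrices as products of elementary matrices with the same sequence of positions. Then we apply the first claim to their entries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
Choose $z_0 \in K^m$ generating $IK$. There is a finite set $\Delta \supset \Sigma$ of closed points outside which $z_0$ lies in $\Lambda_s^m$ and generates $I\Lambda_s$.

For each $s \in \Delta$ choose a good datum $(z_s,c_s)$. In every factor of $K_s$ both $z_s$ and $z_0$ are minimal systems of generators of the maximal ideal. Thus $z_s = \gamma_s z_0$ with $\gamma_s \in \GL_m(K_s)$. The ideal $(+)$ does not change if we multiply $f$ by a unit and divide the $c_i$ by the same unit. Hence we may assume $\gamma_s \in \SL_m(K_s)$.

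By Lemma \ref{lem-approx} there are $\gamma \in \SL_m(K)$ and $c \in K^{m-1}$ which are close to $\gamma_s$ and $c_s$ for $s \in \Delta$ and have entries in $\Lambda_s$ for $s \notin \Delta$. Let $J \subset R$ be the preimage of the ideal of $K$ defined by $(\gamma z_0, c)$ as in $(+)$. Its radical is $I$. By Lemma \ref{lem-open}, $J_s$ has $m$ generators if $s \in \Delta$.

Let $s \notin \Delta$. Then $X$ is regular at $s$, so $I_s^{(n)} = I_s^n \subset I_s^2$. Thus $\gamma z_0$ lifts to a system of generators $f,g_2,\ldots,g_m$ of $I_s$. Lift the $c_i$ to $R_s$ as well. The ideal $(f^N, g_2^q + c_2f,\ldots,g_m^q + c_mf)$ of $R_s$ has radical $I_s$. It is a complete intersection, hence unmixed, and it agrees with $J_s$ at the minimal prime. So it equals $J_s$.
\end{proof}

We conclude with an application to polynomial rings.

\begin{corollary} \label{cor-poly}
Let $A$ be an excellent regular ring whose maximal ideals all have residue fields of positive characteristic. Let $I \subset A[y]$ be the ideal of a curve of pure codimension $m \geq 2$. If $I$ contains a monic polynomial, then $I$ is the radical of an ideal with $m$ generators.
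\end{corollary}

\begin{proof}
The ring $A[y]/I$ is finite over $A$, so its closed points have positive residue characteristic. By Theorem \ref{thm-global}, $I$ is the radical of a local complete intersection ideal $J$. This ideal contains a monic polynomial as well. Mandal and Roy \cite{MR} have shown, for any Noetherian ring $A$, that a local complete intersection ideal $J \subset A[y]$ which contains a monic polynomial and satisfies $\dim A[y]/J \leq 1$ is a set-theoretic complete intersection.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
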